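\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{Dp-rank and the number of cells in distal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, in any distal structure, a definable set of dp-rank $d$ can be covered by $n^{d+o(1)}$ uniformly definable cells, on each of which $n$ given instances of a formula have constant truth values. The exponent is best possible. Thus dp-rank determines the size of strong honest definitions in every distal theory.
\end{abstract}

\section{Introduction}

Much of what is known about distal structures rests on a theorem of Chernikov and Simon \cite{CS}. For each formula $\varphi(x,y)$ there is a formula $\theta$, called a strong honest definition, such that the $\varphi$-type of any point over any finite set $B$ with at least two elements is implied by a single instance of $\theta$ with parameters from $B$. These instances are thought of as cells. This is the one consequence of distality used by Boxall and Kestner \cite{BK} in their proof of the definable $(p,q)$-theorem for distal theories. Their theorem has since been extended to NIP theories by Kaplan \cite{Kaplan} and to NIP formulas by Boxall, Kestner and Rakotonarivo \cite{BKR}. The cells themselves are less well understood. Each point needs only one of them, but the strength of the cutting lemma and of the incidence bounds in \cite{CGS} depends on how many are needed altogether.

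\begin{question}\label{mainquestion}
Let $X$ be a definable set in a distal structure. For which $t$ does every $\varphi(x,y)$ have a strong honest definition such that, for all finite $B$, one can cover $X$ with $O(|B|^t)$ cells?
\end{question}

The problem of finding such bounds is raised by Chernikov, Galvin and Starchenko in \cite{CGS} and again in \cite{ACGZ}. For the real field it is the covering form of an old problem on decomposing arrangements (see \cite{AMS}). So far it has been approached one class of structures at a time. Let $X=M^d$. In the real field, vertical decomposition gives every exponent greater than $2d-4$ when $d\geq 4$, by \cite{CEGS} and \cite{Koltun}. In \cite{CGS} the exponent $2$ is obtained for $d=2$ in o-minimal expansions of fields. In \cite{Anderson} Anderson obtains $2d-2$ for o-minimal expansions of groups (when $d\geq2$), $2d-1$ for weakly o-minimal structures and $3d-2$ for $\mathbb{Q}_p$. He also obtains the optimal exponent $d$ for ordered vector spaces, Presburger arithmetic and a linear reduct of $\mathbb{Q}_p$, and he conjectures that $d$ is the right exponent in all o-minimal structures.

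We answer Question \ref{mainquestion} for all distal structures, up to an arbitrarily small error in the exponent. Say that a formula \emph{crosses} a set if it is true at some point of the set and false at another.

\begin{thm}\label{mainresult}
Let $M$ be a distal $L$-structure and let $X\subseteq M^{|x|}$ be a definable set of dp-rank at most $d$, where $d\in\mathbb{N}$. Let $\varphi(x,y)$ be an $L_M$-formula. Then there is an $L_M$-formula $\theta(x,y_1,...,y_k)$ with the following property. For every $\varepsilon>0$ there is a constant $K$ such that, for every finite $B\subseteq M^{|y|}$ with $|B|\geq 2$, the set $X$ is covered by at most $K|B|^{d+\varepsilon}$ sets of the form $\theta(M,c)$, with $c\in B^k$, none of which is crossed by $\varphi(x,b)$ for any $b\in B$.
\end{thm}

If $X$ has dp-rank $d$ then no exponent smaller than $d$ works for all $\varphi$. We know of no earlier upper bound which depends only on the dp-rank, even for $d=1$. Since dp-rank is subadditive \cite{KOU}, the theorem gives the exponent $|x|+\varepsilon$ in every dp-minimal distal structure, and this includes all the structures listed above. It also gives a cutting lemma, and a Zarankiewicz bound with the semialgebraic exponents of \cite{FPSSZ}, for arbitrary distal structures with dp-rank in place of dimension.

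We should say what is not proved. Our cells form a cover, as in \cite{CGS} and \cite{Anderson}, and need not be disjoint. We do not know whether $\varepsilon$ can be removed from Theorem \ref{mainresult}. Finally, the distal cell decompositions of \cite{CGS} satisfy a further condition: each candidate cell is used unless some element of $B$ lies in a certain definable set attached to it. Anderson states his conjecture for such decompositions. We obtain the bound he predicts, with the error $\varepsilon$, but not this further condition. The applications just mentioned do not need it.

The proof uses Hrushovski's coarse pseudofinite dimension \cite{Hr}, which we recall in \S 2. In \S 3 we show that a point of $X$ cannot pick out more than $d$ parameters each of which has positive dimension over the others, and we deduce a bound on the total dimension of parameters picked out at different scales. In \S 4 we use this to prove Theorem \ref{mainresult}. The consequences are in \S 5.

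\section{Preliminaries}

Throughout, $M$ is an infinite distal $L$-structure. We take distality, which was introduced by Simon in \cite{Sdist}, to include NIP. An \emph{instance} of a formula $\theta(x,z)$ is a set $\theta(M,c)$. Given a finite set of formulas $\Phi(x,y)$, a set is \emph{uncrossed by} $\Phi(x,B)$ if it is not crossed by $\varphi(x,b)$ for any $\varphi\in\Phi$ and $b\in B$. We write $[w]$ for $\{1,...,w\}$. Apart from NIP, we need only the following consequence of distality. It is Theorem 21 in \cite{CS} when $\Phi$ is a single formula, and the general case follows by taking conjunctions.

\begin{Fact}\label{shd}
Let $\Phi(x,y)$ be a finite set of formulas. There is a formula $\theta(x,y_1,...,y_k)$, with $k\geq 1$, such that, for every finite $B\subseteq M^{|y|}$ with $|B|\geq 2$ and every $a\in M^{|x|}$, there is some $c\in B^k$ for which $\theta(M,c)$ contains $a$ and is uncrossed by $\Phi(x,B)$.
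\end{Fact}

We call $\theta$ a strong honest definition for $\Phi$. Note that, for any finite $B$, at most $(|B|+2)^k$ instances of $\theta$ uncrossed by $\Phi(x,B)$ are enough to cover $M^{|x|}$.

When proving Theorem \ref{mainresult} we may add constants to $L$ and then pass to a countable sublanguage which has a strong honest definition for each of its formulas. So we assume that $L$ is countable and that $X$ and all our formulas are without parameters.

The next lemma is the usual passage from cells to cuttings, as in \cite{CStar}.

\begin{lem}\label{cutting}
Let $\varphi(x,y)$ and $\theta(x,z)$ be formulas and let $Z\subseteq M^{|x|}$. Suppose that, for all finite $B$ with $|B|\geq 2$, the set $Z$ is covered by $O(|B|^t)$ instances of $\theta$ uncrossed by $\varphi(x,B)$. Then, for all $r\geq 2$ and all finitely supported probability measures $\nu$ on $M^{|y|}$, the set $Z$ is covered by $O((r\log r)^t)$ instances $\Delta$ of $\theta$ such that
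\[\nu\{b:\varphi(x,b)\text{ crosses }\Delta\}\leq 1/r.\]
The implied constant does not depend on $r$ or $\nu$.
\end{lem}

\proof By NIP, the sets $\{b:\varphi(x,b)\text{ crosses }\theta(M,c)\}$ form a family of finite VC-dimension. By the $\varepsilon$-net theorem \cite{HW}, some $B$ of size $O(r\log r)$ meets every member of this family which has measure greater than $1/r$. We may assume $|B|\geq 2$. Apply the hypothesis to $B$. \endproof

We shall mostly use this with the roles of the variables exchanged, so that it is the space of parameters which is cut up. Fact \ref{shd} and Lemma \ref{cutting} then give the following.

\begin{lem}\label{tubes}
Let $\psi(x,u)$ be a formula. There are a formula $\eta(u,e)$ and a constant $C\geq 1$ with the following property. Let $\tau(x,e)$ be the formula
\[\exists u\exists u^\prime\,\big(\eta(u,e)\wedge\eta(u^\prime,e)\wedge\psi(x,u)\wedge\neg\psi(x,u^\prime)\big).\]
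For all $r\geq 2$ and all finitely supported probability measures $\mu$ on $M^{|x|}$, there is a set $E\subseteq M^{|e|}$ with $|E|\leq r^C$ such that
\begin{enumerate}
\item the sets $\eta(M,e)$, for $e\in E$, cover $M^{|u|}$ and
\item $\mu(\tau(M,e))\leq 1/r$ for all $e\in E$.
\end{enumerate}
\end{lem}

We call $\eta(M,e)$ the \emph{class} of $e$ and $\tau(M,e)$ the \emph{tube} of $e$. Outside the tube, all the formulas $\psi(x,u)$ with $u$ in the class agree.

The following is equivalent, by compactness, to the definition of dp-rank by ict-patterns. See Chapter 4 of \cite{Sbook}.

\begin{defn}\label{dprank}
A definable set $X$ has dp-rank at least $m$ if there are formulas $\tau_1,...,\tau_m$ such that, for every $w\in\mathbb{N}$, there are parameters $e_{p,q}$, for $p\in[m]$ and $q\in[w]$, and points $a_f\in X$, for $f\in[w]^m$, such that $\tau_p(a_f,e_{p,q})$ holds if and only if $f(p)=q$.
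\end{defn}

We now describe the setting for \S 3 and \S 4. Choose a limit ordinal $\alpha$ such that $V_\alpha$ contains $M$ and $\mathbb{R}$, and equip $(V_\alpha,\in)$ with a well-ordering. Let $\mathbb{V}$ be an ultrapower of this structure by a non-principal ultrafilter on $\mathbb{N}$, and let $N\succ M$ be the corresponding ultrapower of $M$. We write $X$ also for $X(N)$. We name countably many elements of $\mathbb{V}$ by constants, among them the sets defined in $N$ by $L$-formulas and an infinite integer $n$. Then $\mathbb{V}$ is $\aleph_1$-saturated.

In this setting ``formula'' still means $L$-formula, but ``definable'' and ``type'' refer to $\mathbb{V}$. The letters $F$ and $G$ denote tuples from $\mathbb{V}$ of standard finite length. The statements above transfer to pseudofinite (that is, internally finite) sets in $N$. Because of the well-ordering, an object whose existence they provide can be chosen to be definable over the data.

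For a non-empty pseudofinite set $Y$, let $\delta(Y)\in[0,\infty]$ be the standard part of $\log|Y|/\log n$. For an element or finite tuple $a$, let
\[\delta(a/F)=\inf\{\delta(Y):Y\text{ is pseudofinite, definable over }F\text{ and }a\in Y\},\]
and write $\delta(a)$ when $F$ is empty. Cardinality is definable in $\mathbb{V}$. So the dimension of a definable set depends only on its definition and the type of the parameters, which is the continuity assumption needed for the following facts. They are in \S 2 of \cite{Hr} and \S 2 of \cite{BB}.

\begin{Fact}\label{dimension}
Suppose $\delta(a/F)$ and $\delta(b/F)$ are finite.
\begin{enumerate}
\item $\delta(a/F)$ depends only on $tp(aF)$, does not increase when $F$ is enlarged and is $0$ if $a$ is definable over $F$.
\item $\delta(ab/F)=\delta(b/F)+\delta(a/Fb)$. In particular,
\[\delta(a/F)-\delta(a/Fb)=\delta(b/F)-\delta(b/Fa).\]
\item If $Y\neq\emptyset$ is definable over $F$ and $\delta(Y)$ is finite, then some $c\in Y$ has $\delta(c/F)=\delta(Y)$.
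\item For every $G$, some $a^\prime\models tp(a/F)$ has $\delta(a^\prime/FG)=\delta(a/F)$.
\end{enumerate}
\end{Fact}

We shall also need a standard sampling argument.

\begin{lem}\label{sampling}
Let $D$ be definable over $F$ and let $P\subseteq D$ be non-empty and definable over $Fa$. Suppose $\delta(D)$ and $\delta(a/F)$ are finite and let $\kappa>0$. Then there is a set $R\subseteq D$, definable over $F$, which meets $P$ and has $\delta(R)\leq\delta(D)-\delta(P)+\kappa$.
\end{lem}

\proof Write $P=P(a)$, where $x\mapsto P(x)$ is definable over $F$. Choose a rational $q$ with $\delta(P)-\kappa<q<\delta(P)$. There is a set $Y\ni a$, definable over $F$ and with $\delta(Y)$ finite, such that $P(x)\subseteq D$ and $|P(x)|\geq n^q$ for all $x\in Y$. A random sample of $\lceil|D|n^{-q}(1+\ln|Y|)\rceil$ elements of $D$ misses a given $P(x)$ with probability less than $1/|Y|$. So some such sample meets $P(x)$ for every $x\in Y$. Let $R$ be the least one. Since $\ln|Y|=O(\ln n)$, we have $\delta(R)\leq\delta(D)-q$. \endproof

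\section{Selecting parameters from lists}

In this section $X$ has dp-rank at most $d$ and $\psi(x,u)$ is a fixed formula. A \emph{list} is a pseudofinite sequence of elements of $N^{|u|}$.

\begin{defn}
We say $u$ is \emph{selected by $a$ over $G$} if, in some list definable over $G$, it is the first entry satisfying $\psi(a,u)$.
\end{defn}

Such a $u$ is definable over $Ga$. The next lemma is the only place where the bound on dp-rank is used. It is related in spirit to Simon's observation, in \S 2 of \cite{Sdp}, that a point which breaks as many mutually indiscernible sequences as its dp-rank allows is pinned down by them. The difficulty here is that the tuples $(u_1,...,u_m)$ may range over a set which is too sparse to contain any grid. We shall get round this by trading the $u_i$, one at a time, for tubes of much smaller dimension.

\begin{lem}\label{rank}
Let $a\in X$ and $u_1,...,u_m\in N^{|u|}$, with $\delta(au_1...u_m)$ finite. Suppose that, for each $i\in[m]$, there is a tuple $G_i$ such that
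\begin{enumerate}
\item $G_i$ contains $u_{i^\prime}$ for all $i^\prime\neq i$,
\item $u_i$ is selected by $a$ over $G_i$ and
\item $\delta(u_i/G_i)>0$.
\end{enumerate}
Then $m\leq d$.
\end{lem}

\proof Let $\eta$, $\tau$ and $C$ be given by Lemma \ref{tubes} for $\psi$. Let $\Lambda=\delta(u_1...u_m)$ and write $u_I$ for $(u_i)_{i\in I}$. For $0\leq j\leq m$, a positive integer $w$ and $\gamma>0$, a \emph{$(j,w,\gamma)$-system} consists of
\begin{itemize}
\item a set $I\subseteq[m]$ of size $m-j$,
\item a tuple $F$ containing parameters $e_{p,q}$, for $p\in[j]$ and $q\in[w]$,
\item points $a_f\in X$ with $\delta(a_f)$ finite, for $f\in[w]^j$, and
\item tuples $G_{f,i}$, for $f\in[w]^j$ and $i\in I$,
\end{itemize}
such that the following always hold.
\begin{enumerate}
\item[(a)] $\tau(a_f,e_{p,q})$ holds if and only if $f(p)=q$.
\item[(b)] $G_{f,i}$ contains $u_{I\setminus\{i\}}$, and $u_i$ is selected by $a_f$ over $G_{f,i}$.
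\item[(c)] $\delta(u_i/FG_{f,i})\geq\gamma$.
\end{enumerate}
The set $[w]^0$ has one element. So our hypothesis provides a $\gamma_0>0$ such that there is a $(0,w,\gamma_0)$-system for every $w$. We shall prove the following.

\medskip\noindent\emph{Claim.} For all $j<m$, $\gamma>0$ and $w^\prime$, there is some $w$ such that, if there is a $(j,w,\gamma)$-system, then there is a $(j+1,w^\prime,\gamma/2)$-system.\medskip

It follows by induction that there is an $(m,w,2^{-m}\gamma_0)$-system for every $w$. By (a), the formula $\tau$ then witnesses that $X$ has dp-rank at least $m$, and so $m\leq d$.

To prove the claim we first fix some constants. Choose a rational $\sigma>0$ with $w^\prime C\sigma\leq\gamma/4$. Choose an integer $K$ so large that $\kappa=C\sigma/K$ satisfies
\[\kappa\leq\sigma/4\quad\text{and}\quad 4\Lambda\kappa/\sigma\leq\gamma/4.\]
A \emph{box of side $t$} is a product of $j$ sets of size $t$. By the product version of the pigeonhole principle, there are integers $w^\prime=t_0<t_1<...<t_K$ such that every colouring of a box of side $t_{k+1}$ with $2^{(w^\prime)^2}$ colours is constant on some box of side $t_k$ inside it. Let $w=t_K$.

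Consider a $(j,w,\gamma^\prime)$-system with $\gamma^\prime\geq3\gamma/4$. For each $f$ choose a set $Y_f\subseteq N^{|x|}$ containing $a_f$, definable over $F$, with $\delta(Y_f)\leq\delta(a_f/F)+\sigma/2$. Apply Lemma \ref{tubes}, with $r=\lceil n^\sigma\rceil$, to the average of the uniform measures on the sets $Y_f$. We obtain a set $E$, definable over $F$, with $\delta(E)\leq C\sigma$. The tube of any $e\in E$ contains at most $w^j|Y_f|/r$ points of $Y_f$. Therefore, for all $e\in E$ and all $f$,
\begin{equation}\label{small}
\tau(a_f,e)\quad\text{implies}\quad\delta(a_f/Fe)\leq\delta(a_f/F)-\sigma/2.
\end{equation}

Take any $i\in I$ and any $e_0\in E$ whose class contains $u_i$. We check that the tube of $e_0$ contains every $a_f$. If it did not contain $a_f$, then $\psi(a_f,u)$ would hold for all $u$ in the class of $e_0$. In the list from which $a_f$ selects $u_i$, the first entry belonging to this class would then be $u_i$. So $u_i$ would be definable over $G_{f,i}e_0$, giving $\delta(u_i/FG_{f,i})\leq C\sigma<\gamma^\prime$. This contradicts (c).

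Let $\bar a=(a_f)_f$. Let $S_k(\bar a)$ be the set of $e\in E$ such that $\tau(a_f,e)$ holds for all $f$ in some box of side $t_k$ in $[w]^j$. Then
\[E\supseteq S_0(\bar a)\supseteq...\supseteq S_K(\bar a)\ni e_0.\]
So there is some $k<K$ such that, putting $s=\delta(S_k(\bar a))$, we have $\delta(S_{k+1}(\bar a))\geq s-\kappa$. Let $Z$ be a tuple consisting of $F$, $\bar a$, $u_I$ and all the $G_{f,i}$. By Fact \ref{dimension} there is some $e\in S_{k+1}(\bar a)$ with
\begin{equation}\label{generic}
\delta(e/Z)\geq s-\kappa.
\end{equation}

\medskip\noindent\emph{Case 1: $\delta(e/Fu_{I\setminus\{i\}})\leq s$ for all $i\in I$.} By (b) and (\ref{generic}),
\[\delta(u_i/FG_{f,i})-\delta(u_i/FG_{f,i}e)=\delta(e/FG_{f,i})-\delta(e/FG_{f,i}u_i)\leq\kappa.\]
So replacing $F$ with $Fe$ gives a $(j,w,\gamma^\prime-\kappa)$-system. Choose $f$ such that $\tau(a_f,e)$ holds. By (\ref{small}), (\ref{generic}) and part 2 of Fact \ref{dimension},
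\[\delta(e/F)\geq\delta(e/Fa_f)+\sigma/2\geq s+\sigma/4.\]
Hence
\[\delta(u_I/F)-\delta(u_I/Fe)=\delta(e/F)-\delta(e/Fu_I)\geq\sigma/4.\]

Start from the given $(j,w,\gamma)$-system and repeat this construction for as long as Case 1 occurs. Since $0\leq\delta(u_I/F)\leq\Lambda$, it occurs at most $4\Lambda/\sigma$ times. By the choice of $\kappa$, we have $\gamma^\prime\geq3\gamma/4$ throughout. So we arrive at a system for which the other case holds.

\medskip\noindent\emph{Case 2: $\delta(e/F^+)>s$, where $F^+=Fu_{I\setminus\{i\}}$, for some $i\in I$.} Choose realisations $\bar a^qe^q$ of $tp(\bar ae/F^+)$, for $q\in[w^\prime]$, each of which has dimension $\delta(\bar ae/F^+)$ over $F^+$ and the earlier ones. By part 2 of Fact \ref{dimension}, for all $q\neq q^\prime$,
\[\delta(e^{q^\prime}/F^+\bar a^q)=\delta(e/F^+)>s.\]
The set $S_k(\bar a^q)$ is definable over $F\bar a^q$ and has dimension $s$. Therefore $e^{q^\prime}\notin S_k(\bar a^q)$.

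Let $Q$ be a box of side $t_{k+1}$ such that $\tau(a_f,e)$ holds for all $f\in Q$. Colour each $f\in Q$ with the set of pairs $(q,q^\prime)$ for which $\tau(a^q_f,e^{q^\prime})$ holds. The colouring is constant on some box $Q^\prime\subseteq Q$ of side $t_k$. The colour of $Q^\prime$ contains every pair $(q,q)$. It contains no other pair, because $e^{q^\prime}\notin S_k(\bar a^q)$ for $q\neq q^\prime$. Shrink $Q^\prime$ to have side $w^\prime$ and identify it with $[w^\prime]^j$, renumbering the $e_{p,q}$ accordingly.

The new system has index set $I\setminus\{i\}$, tuple $Fe^1...e^{w^\prime}$, additional parameters $e_{j+1,q}=e^q$ and points $a_{(f,q)}=a^q_f$. We have just arranged (a). By saturation, for each $q$ there are tuples $G^q_{f,i^\prime}$ which, together with $\bar a^q$, have the same type over $F^+$ as the $G_{f,i^\prime}$ together with $\bar a$. Since $F^+$ contains $u_{I\setminus\{i\}}$, these tuples satisfy (b). Finally, for $i^\prime\in I\setminus\{i\}$,
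\[\delta(u_{i^\prime}/Fe^1...e^{w^\prime}G^q_{f,i^\prime})\geq\gamma^\prime-\delta(e^1...e^{w^\prime}/F)\geq3\gamma/4-w^\prime C\sigma\geq\gamma/2.\]
This gives (c) and proves the claim. \endproof

In the next lemma one should think of $u_i$ as occupying a time interval $(s_i,t_i]$, whose length pays for its dimension over what is known at time $s_i$. The conclusion does not depend on how many parameters there are.

\begin{lem}\label{packing}
Let $a\in X$ with $\delta(a)$ finite. Let $u_1,...,u_l\in N^{|u|}$ and let $0\leq s_i<t_i$ be real numbers with $t_1\leq...\leq t_l$. Suppose that, for each $i\in[l]$,
\begin{enumerate}
\item $u_i$ is selected by $a$ over $u_1...u_{i-1}$ and
\item $\delta(u_i/(u_j:t_j\leq s_i))\leq t_i-s_i$.
\end{enumerate}
Then $\delta(u_1...u_l)\leq d\,t_l$.
\end{lem}

\proof Each $u_i$ is definable over $a$, so all dimensions below are finite. We define $S\subseteq[l]$ by downward induction. Having decided which $j>i$ belong to $S$, let $G_i$ consist of $u_1,...,u_{i-1}$ and those $u_j$ with $j>i$, $j\in S$ and $s_j<t_i$. Put $i$ in $S$ if and only if $\delta(u_i/G_i)>0$.

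For $t>0$ let $S_t=\{i\in S:s_i<t\leq t_i\}$. If $i$ and $j$ are distinct members of $S_t$, then $s_j<t_i$ and so $G_i$ contains $u_j$. Thus $|S_t|\leq d$, by Lemma \ref{rank}. Integrating over $t$ gives
\[\sum_{i\in S}(t_i-s_i)\leq d\,t_l.\]

Now reorder the parameters. Place $u_i$ at time $s_i$ if $i\in S$ and at time $t_i$ if $i\notin S$. Among those placed at the same time, let the ones with $i\notin S$ come first, in order of index. If $i\in S$, then every $u_j$ with $t_j\leq s_i$ precedes $u_i$, so $u_i$ has dimension at most $t_i-s_i$ over its predecessors. If $i\notin S$, then all of $G_i$ precedes $u_i$, so $u_i$ has dimension $0$ over its predecessors. The result follows by additivity. \endproof

\section{Proof of the main result}

Let $X$, $d$ and $\varphi(x,y)$ be as in Theorem \ref{mainresult}. From now on $\eta(y,e)$, $\tau(x,e)$ and $C$ are those given by Lemma \ref{tubes} for $\varphi$. Let $\Phi(x,e)$ consist of the two formulas
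\[\forall y\,(\eta(y,e)\rightarrow\varphi(x,y))\quad\text{and}\quad\forall y\,(\eta(y,e)\rightarrow\neg\varphi(x,y)).\]
Let $\chi(x,v)$ be a strong honest definition for $\Phi$, where $v$ consists of $k_0$ tuples of the sort of $e$. By the usual coding we regard instances of $\tau$ and of $\chi$ as instances of a single formula $\psi$, to which we apply \S 3.

We first deal with one point at a time.

\begin{Proposition}\label{onepoint}
Let $B\subseteq N^{|y|}$ be named by a constant and have $|B|=n$. Let $a\in X$ with $\delta(a)$ finite, and let $\varepsilon>0$. Then there are $l\in\mathbb{N}$ and parameters $v_1,...,v_l$ such that
\begin{enumerate}
\item $N\models\chi(a,v_i)$ for all $i\in[l]$,
\item for each $b\in B$, some $\chi(N,v_i)$ is not crossed by $\varphi(x,b)$ and
\item $\delta(v_1...v_l)\leq d+\varepsilon$.
\end{enumerate}
\end{Proposition}

\proof Let $\Lambda=\delta(a)$. Choose a small rational $\rho>0$ and then a rational $\kappa$ with $0<\kappa\leq\rho/2$, so that
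\[T=1+8\kappa\Lambda/\rho+\kappa+k_0C\rho\]
satisfies $dT\leq d+\varepsilon$.

We build a finite tree. Along the way we choose parameters for $\tau$ and $\chi$, each definable over $a$, and give each a starting time and a finishing time. A node is a triple $(F,D,t)$, where $F$ is a tuple of parameters already chosen, $D\subseteq B$ is non-empty and definable over $F$, and $t\geq 0$ is real. A node at depth $h$ will satisfy the following conditions.
\begin{enumerate}
\item[(i)] $\delta(a/F)\leq\Lambda-h\rho/2$.
\item[(ii)] $\delta(D)\leq1-t+4\kappa h$.
\item[(iii)] Every entry of $F$ has finishing time at most $t$.
\end{enumerate}
The root is $(\emptyset,B,0)$. We now describe what is done at a node $(F,D,t)$ of depth $h$.

Choose $Y_0\subseteq N^{|x|}$ containing $a$, definable over $F$, with $\delta(Y_0)\leq\delta(a/F)+\kappa$. Apply Lemma \ref{tubes} to the uniform measure on $Y_0$, with $r=\lceil n^\rho\rceil$. We obtain a set $E$, definable over $F$, with $\delta(E)\leq C\rho$. For $b\in D$, let $e(b)$ be the least element of $E$ whose class contains $b$.

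There is a list, definable over $F$, of at most $(|E|+2)^{k_0}$ parameters for $\chi$ whose instances cover $N^{|x|}$ and are uncrossed by $\Phi(x,E)$. Let $v$ be the entry selected by $a$. Then $\delta(v/F)\leq k_0C\rho$. We give $v$ starting time $t$ and finishing time $t+k_0C\rho$. If $b\in D$ and $\tau(a,e(b))$ fails, then $a$ satisfies one of the two formulas in $\Phi(x,e(b))$, and so all of $\chi(N,v)$ satisfies it. Therefore
\begin{equation}\label{decided}
b\in D\text{ and }\neg\tau(a,e(b))\quad\text{imply that}\quad\varphi(x,b)\text{ does not cross }\chi(N,v).
\end{equation}

The remaining elements of $D$ will be passed to the children of the node. Let $F_0=F$ and $D_0=D$. Suppose we have $F_i\supseteq F$, definable over $a$, and $D_i\subseteq D$, definable over $F_i$. Let
\[P_i(x)=\{b\in D_i:N\models\tau(x,e(b))\}.\]
If $P_i(a)$ is empty we stop. Otherwise let $p_i=\delta(P_i(a))$. Since $P_i(a)$ is definable over $Fa$, Lemma \ref{sampling} gives a set $R_i\subseteq D$ which meets $P_i(a)$, is definable over the original tuple $F$ and has $\delta(R_i)\leq\delta(D)-p_i+\kappa$. List the parameters $e(b)$, for $b\in R_i\cap D_i$, in a way which is definable over $F_i$. Let $u_i$ be the first entry whose tube contains $a$. We give $u_i$ starting time $t$ and finishing time
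\[t_i=t+\delta(D)-p_i+\kappa.\]
Thus $u_i$ is selected by $a$ over $F_i$, and $\delta(u_i/F)\leq\delta(R_i)\leq t_i-t$.

Let $F_{i+1}=F_iu_i$. Choose a rational $q$ with $p_i<q\leq p_i+\kappa$. Choose $Y_{i+1}\subseteq N^{|x|}$ containing $a$, definable over $F_{i+1}$, such that $\delta(Y_{i+1})\leq\delta(a/F_{i+1})+\kappa$ and $|P_i(x)|\leq n^q$ for all $x\in Y_{i+1}$. Let
\[H_i=\{b\in D_i:|\tau(Y_{i+1},e(b))|\geq n^{-2\kappa}|Y_{i+1}|\}\quad\text{and}\quad D_{i+1}=D_i\setminus H_i.\]
If $H_i$ is non-empty, we make $(F_{i+1},H_i,t_i)$ a child of the node. In either case we continue with $F_{i+1}$ and $D_{i+1}$.

We check the three conditions for such a child. The tube of $u_0$ contains $a$ and at most $n^{-\rho}|Y_0|$ points of $Y_0$. So
\[\delta(a/F_{i+1})\leq\delta(a/Fu_0)\leq\delta(a/F)+\kappa-\rho\leq\delta(a/F)-\rho/2,\]
which gives (i). Counting the pairs $(x,b)\in Y_{i+1}\times H_i$ which satisfy $\tau(x,e(b))$ in two ways, we get $|H_i|\leq n^{q+2\kappa}$. So
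\[\delta(H_i)\leq p_i+3\kappa=t+\delta(D)-t_i+4\kappa\leq1-t_i+4\kappa(h+1),\]
which gives (ii). The sets $P_i(a)$ decrease with $i$, so $t<t_0\leq t_1\leq...$, which gives (iii).

The process at a node stops after finitely many steps. Indeed, for $i\geq1$ we have $u_i=e(b)$ for some $b\in D_{i-1}\setminus H_{i-1}$. So the tube of $u_i$ contains $a$ and fewer than $n^{-2\kappa}|Y_i|$ points of $Y_i$, and therefore $\delta(a/F_{i+1})\leq\delta(a/F_i)-\kappa$. By (i), every node has depth at most $2\Lambda/\rho$. Hence the tree is finite.

Let $v_1,...,v_l$ be the parameters $v$ chosen at its nodes. Condition 1 is clear. For condition 2, let $b\in B$ and take a node $(F,D,t)$ of greatest depth such that $b\in D$. If $\tau(a,e(b))$ held, then $b$ would belong to $P_i(a)$ for as long as it belonged to $D_i$. The process stops only when $P_i(a)$ is empty, so $b$ would belong to some $H_i$, contrary to the choice of node. So (\ref{decided}) applies.

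For condition 3, order all the chosen parameters by finishing time, breaking ties by the order in which they were chosen. Each is selected by $a$ over its predecessors. By (iii) and the bounds on $\delta(v/F)$ and $\delta(u_i/F)$, the second hypothesis of Lemma \ref{packing} also holds. By (ii), every node has $t\leq t+\delta(D)\leq1+8\kappa\Lambda/\rho$, so all finishing times are at most $T$. Lemma \ref{packing} shows that the tuple of all chosen parameters has dimension at most $dT\leq d+\varepsilon$. \endproof

The number $l$ depends on $\varepsilon$, and the $v_i$ need not come from $B$. Two more uses of Fact \ref{shd} will put this right. Let $\chi^\prime(x,z)$ be a strong honest definition for $\chi$. Let $\xi(z,y_1,...,y_k)$ be a strong honest definition for the two formulas
\[\forall x\,(\chi^\prime(x,z)\rightarrow\varphi(x,y))\quad\text{and}\quad\forall x\,(\chi^\prime(x,z)\rightarrow\neg\varphi(x,y)),\]
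with $z$ as the object variable. Let $\theta^\prime(x,y_1,...,y_k)$ be
\[\exists z\,(\xi(z,y_1,...,y_k)\wedge\chi^\prime(x,z)).\]
For finite $B$ with $|B|\geq2$, a \emph{cell of $B$} will mean a set $\theta^\prime(M,c)$, with $c\in B^k$, which is uncrossed by $\varphi(x,B)$.

Every instance $\chi^\prime(M,z_0)$ which is uncrossed by $\varphi(x,B)$ is contained in a cell of $B$. To see this, apply the defining property of $\xi$ to $z_0$ and $B$, obtaining $c\in B^k$. For each $b\in B$, the sets $\chi^\prime(M,z)$ with $M\models\xi(z,c)$ are then either all contained in $\varphi(M,b)$ or all disjoint from it. Their union is $\theta^\prime(M,c)$.

It is enough to show that, for each $\varepsilon\in(0,1]$ and all sufficiently large finite $B$, the set $X$ is covered by at most $|B|^{d+\varepsilon}$ cells of $B$. For then we may let $\theta$ combine $\theta^\prime$ with a strong honest definition for $\varphi$, using an equality between two extra parameters from $B$ to decide which of them applies. The latter takes care of small $B$.

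Suppose this fails for some $\varepsilon$. Then there are counterexamples $B$ with $n=|B|$ arbitrarily large. For the moment $n$ is a standard integer. Choose a point of $X$ from each atom, meeting $X$, of the Boolean algebra generated by the cells of $B$. By NIP and the Sauer--Shelah lemma there are $n^{O(1)}$ such points, and any set of cells which covers them covers $X$. As long as some cell contains a proportion at least $n^{-d-\varepsilon/2}$ of the remaining points, remove the points in that cell. If this exhausted the points, it would do so in $O(n^{d+\varepsilon/2}\log n)$ steps, which is fewer than $n^{d+\varepsilon}$ for large $n$. So we are left with a non-empty finite subset of $X$ of which every cell contains a proportion less than $n^{-d-\varepsilon/2}$.

Sample $n^{2d+2}$ points from this subset, independently and uniformly. By Hoeffding's inequality, the proportion of the sample in a given cell exceeds its expectation by $n^{-d-1/2}$ with probability at most $\exp(-2n)$. There are at most $n^k$ cells. So, for large $n$, there is a sequence $A$ of $n^{2d+2}$ points of $X$ such that
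\begin{equation}\label{spread}
\text{every cell of $B$ contains at most $2n^{d+2-\varepsilon/2}$ terms of $A$.}
\end{equation}

Now pass to $\mathbb{V}$, using a sequence of such counterexamples with $n\rightarrow\infty$, and name the resulting $n$, $B$ and $A$ by constants. Then (\ref{spread}) holds in $\mathbb{V}$. Choose an index $j$ for $A$ with $\delta(j)=2d+2$ and let $a$ be the $j$th term of $A$. Then $\delta(a)$ is finite. Let $v_1,...,v_l$ be given by Proposition \ref{onepoint}, with $\varepsilon/4$ in place of $\varepsilon$.

There is a cover of $N^{|x|}$, definable over $v_1...v_l$, by a standard finite number of instances of $\chi^\prime$ which are crossed by no $\chi(x,v_i)$. Let $\chi^\prime(N,z_0)$ be one which contains $a$. Then $\delta(z_0)\leq d+\varepsilon/4$. This set is contained in every $\chi(N,v_i)$, so it is uncrossed by $\varphi(x,B)$. It is therefore contained in a cell $\theta^\prime(N,c)$ of $B$, and we may take $c$ to be definable over $z_0$. As this cell contains $a$, (\ref{spread}) gives $\delta(j/c)\leq d+2-\varepsilon/2$. Hence
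\[2d+2=\delta(j)\leq\delta(c)+\delta(j/c)\leq2d+2-\varepsilon/4,\]
which is absurd. Theorem \ref{mainresult} is proved.

\section{Consequences}

We return to an arbitrary distal structure $M$ and allow parameters in formulas. We first record that the exponent in Theorem \ref{mainresult} is the right one. The second quantity below is the supremum of the dual VC-densities of formulas on $X$, whose relation to dp-rank is studied in \cite{ADHMS}.

\begin{cor}\label{equal}
For a definable set $X$ in a distal structure, the following quantities are equal, provided all infinite values are identified.
\begin{enumerate}
\item The dp-rank of $X$.
\item The infimum of those $t\geq0$ such that, for every $\varphi$, the points of $X$ realise $O(|B|^t)$ $\varphi$-types over any non-empty finite set $B$.
\item The infimum of those $t\geq0$ which have the property in Question \ref{mainquestion}.
\end{enumerate}
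\end{cor}

\proof Suppose $X$ has dp-rank at least $m$, and code the formulas of Definition \ref{dprank} by one formula $\varphi$. Then $X$ realises $w^m$ $\varphi$-types over a set of size $mw$, for every $w$. So the first quantity is at most the second. The second is at most the third because the points of a cell share their $\varphi$-type. The third is at most the first by Theorem \ref{mainresult}, once $\theta$ has been combined with a strong honest definition for $\varphi$ as in \S 4. \endproof

Theorem \ref{mainresult} and Lemma \ref{cutting} immediately give a cutting lemma.

\begin{cor}\label{optimalcutting}
Let $X$, $d$, $\varphi$ and $\theta$ be as in Theorem \ref{mainresult} and let $t>d$. There is a constant $K$ such that, for all $r\geq1$ and all finitely supported probability measures $\nu$ on $M^{|y|}$, the set $X$ is covered by at most $Kr^t$ instances of $\theta$, each of which is crossed by $\varphi(x,b)$ only for a set of $b$ of measure at most $1/r$.
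\end{cor}

For semialgebraic relations the next bound is due to Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}. We deduce it from cuttings by the method of \cite{CGS}.

\begin{cor}\label{zarankiewicz}
Let $X_1$ and $X_2$ be infinite definable sets of finite dp-ranks $d_1$ and $d_2$ in a distal structure. Let $\Gamma\subseteq X_1\times X_2$ be definable, let $s$ be a positive integer and let $t_1>d_1$ and $t_2>d_2$. If $P\subseteq X_1$ and $Q\subseteq X_2$ have sizes $m$ and $n$, and $\Gamma\cap(P\times Q)$ contains no $K_{s,s}$, then
\[|\Gamma\cap(P\times Q)|=O\Big(m^{\frac{t_2(t_1-1)}{t_1t_2-1}}\,n^{\frac{t_1(t_2-1)}{t_1t_2-1}}+m+n\Big).\]
The implied constant does not depend on $P$ or $Q$.
\end{cor}

\proof By Corollary \ref{optimalcutting}, for each $r\geq1$ there is a set $\Delta$ which contains at least $m/(Kr^{t_1})$ points of $P$ and is crossed by $\Gamma(x,q)$ for at most $n/r$ elements $q\in Q$. If $\Delta$ contains at least $s$ points of $P$, then it is contained in $\Gamma(M,q)$ for fewer than $s$ elements $q\in Q$. Taking $r=(m/(sK))^{1/t_1}$, we find a point of $P$ of degree $O(nm^{-1/t_1}+1)$. (This is trivial if that value of $r$ is less than $1$.) Deleting the point and repeating gives the bound $O(nm^{1-1/t_1}+m)$. By symmetry we also have the bound
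\begin{equation}\label{weak}
O(mn^{1-1/t_2}+n).
\end{equation}

If $m\leq n^{1/t_2}$ then (\ref{weak}) is $O(n)$. Otherwise let $r=(m^{t_2}/n)^{1/(t_1t_2-1)}$, so that $r>1$. If $m/(Kr^{t_1})<s$ then $n^{t_1}=O(m)$, and we have seen that some point of $P$ has degree $O(1)$. If not, apply (\ref{weak}) to $P\cap\Delta$ and the elements of $Q$ which cross $\Delta$. Some point of $P\cap\Delta$ then has degree
\[O\big((n/r)^{1-1/t_2}+nr^{t_1-1}/m+1\big)=O\Big((n^{t_1}/m)^{\frac{t_2-1}{t_1t_2-1}}+1\Big).\]
Delete a point of this degree and repeat until at most $n^{1/t_2}$ points remain. Summing the degrees of the deleted points gives the result. \endproof

\end{document}
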